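\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}\newcommand{\W}{\mathcal{W}}\newcommand{\K}{\mathcal{K}}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Fix}{\mathrm{Fix}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}

\title{Liv\v{s}ic theorem beyond uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that periodic orbits are the only obstruction to solving the real cohomological equation over a $C^1$-open and dense set of volume preserving partially hyperbolic diffeomorphisms, with center of any dimension. For cocycles with values in the diffeomorphism group of a closed manifold, with no localization or bunching hypothesis, we prove the same over open sets of robustly transitive non-hyperbolic diffeomorphisms and over all ergodic automorphisms of tori. This takes the theorem of Avila, Kocsard and Liu out of the hyperbolic setting.
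\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon M\to M$ be a dynamical system and $G$ a topological group. A map $A\colon M\to G$, seen as a cocycle over $f$, is a \emph{coboundary} if the cohomological equation
\begin{equation}\label{eq:coh}
A(x)=u(f(x))\,u(x)^{-1},\quad\forall x\in M,
\end{equation}
has a continuous solution $u\colon M\to G$. For this to happen, $A$ has to satisfy the \emph{periodic orbit condition}
\begin{equation}\tag{POC}
A(f^{n-1}(p))\cdots A(p)=e_G,\quad\forall p\in\Fix(f^n),\ \forall n\geq1.
\end{equation}
Liv\v{s}ic \cite{Liv} discovered that this condition is sufficient when $f$ is hyperbolic, $G=\R$ and $A$ is H\"older continuous.

The restrictions on the group have been gradually removed. After the local results of Ni\c{t}ic\u{a} and T\"or\"ok \cite{NT} and of de la Llave and Windsor \cite{LW}, Kalinin \cite{Kal} settled the case of matrices. Kocsard and Potrie \cite{KP} dealt with circle diffeomorphisms, and Avila, Kocsard and Liu \cite{AKL} with diffeomorphisms of any closed manifold. In all these works, as in the recent papers \cite{KS,Sad} on periodic data, the base is uniformly hyperbolic.

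For partially hyperbolic bases the theory has taken another route. Such a map may have no periodic points, as happens for most time-$t$ maps of an Anosov flow. Katok and Kononenko \cite{KK} and Wilkinson \cite{Wil} therefore replaced (POC) by the vanishing of certain series attached to all closed paths made of stable and unstable arcs.

Much less is known about (POC) itself outside the hyperbolic setting. Veech \cite{Vee} showed that it suffices for smooth real functions over ergodic toral automorphisms. For hyperbolic measures it yields measurable solutions; see \cite[Supplement]{KH} for real cocycles and \cite{BP} for matrices. In the real case, \cite{Wil} makes these solutions continuous if the measure is a volume and $f$ is accessible and center bunched.

The purpose of this paper is to show that Liv\v{s}ic's criterion, in its original form, is typical in partially hyperbolic dynamics, and that its non-commutative versions do not require hyperbolicity either. We know of no earlier global non-commutative Liv\v{s}ic theorem, with continuous solutions, over an open set of non-hyperbolic diffeomorphisms.

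\subsection{Main results}

Throughout, $M$ and $N$ are closed manifolds, $M$ is connected, $1<r\leq\infty$, and
\[
\G:=\bigcap_{s<r}\Diff^s(N).
\]
So $\G=\Diff^\infty(N)$ when $r=\infty$. A cocycle $A\colon M\to\G$ has \emph{subexponential growth} if the first derivatives of its $n$-fold products and of their inverses are uniformly $e^{o(n)}$ (see \S\ref{sec:prelim} for all definitions).

\begin{theorem}\label{thm:typical}
Consider either of the following spaces of diffeomorphisms of $M$:
\begin{enumerate}
\item[(i)] the volume preserving partially hyperbolic ones of class $C^k$, $k\geq2$;
\item[(ii)] the robustly transitive partially hyperbolic ones of class $C^1$ with one-di\-men\-sional center.
\end{enumerate}
For every $f$ in a $C^1$-open and $C^1$-dense subset of this space, the following hold.
\begin{enumerate}
\item A H\"older function $\varphi\colon M\to\R$ equals $u\circ f-u$ for some H\"older function $u$ if and only if its sum along every periodic orbit vanishes.
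\item A H\"older cocycle $A\colon M\to\G$ is a coboundary if and only if it satisfies \textup{(POC)} and has subexponential growth.
\end{enumerate}
\end{theorem}

The growth condition always holds for compact and for unipotent groups. The next result removes it for all cocycles when the strong foliations are minimal.

\begin{theorem}\label{thm:minimal}
Let $f$ be a partially hyperbolic $C^1$-diffeomorphism which has a blender and whose strong stable and strong unstable foliations are minimal. Then a H\"older cocycle $A\colon M\to\G$ is a coboundary if and only if it satisfies \textup{(POC)}.
\end{theorem}

\begin{corollary}\label{cor}
The conclusion of Theorem~\ref{thm:minimal} holds on a $C^1$-open and dense subset of the robustly transitive partially hyperbolic diffeomorphisms with one-dimensional center and a periodic center circle.
\end{corollary}

None of these maps is hyperbolic. They include open sets accumulating on the time-one map of any transitive Anosov flow, and on the product of any transitive Anosov diffeomorphism with the identity of the circle \cite{BD96}. Our last result covers the opposite situation, where there may be no hyperbolic periodic point at all.

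\begin{theorem}\label{thm:torus}
Let $f$ be an ergodic automorphism of $\T^d$. A H\"older cocycle $A\colon\T^d\to\G$ satisfies \textup{(POC)} if and only if \eqref{eq:coh} has a H\"older solution $u\colon\T^d\to\G$.
\end{theorem}

If $A$ takes values in a closed subgroup of $\G$, the solution can be chosen in that subgroup. In particular, all these results apply to matrix cocycles. We do not know whether the growth condition can be dropped on the whole open and dense set of Theorem~\ref{thm:typical}. For non-commutative cocycles, H\"older regularity of $u$ is claimed only in Theorem~\ref{thm:torus}.

The scheme of first killing the fibered Lyapunov exponents and then building the solution comes from \cite{Kal,KP,AKL}. Both steps rely there on the Anosov closing lemma, which fails in our setting. We use a blender to replace an orbit segment by a homoclinic orbit that shadows it with no error in the center direction. This controls the cocycle on returns to one open set, and accessibility then spreads the control over $M$. Blenders and accessibility were first combined, in order to prove ergodicity, in \cite{RRTU,ACW}. On tori we use periodic orbits to halve the length of an orbit segment repeatedly.

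\section{Preliminaries and notations}\label{sec:prelim}

\subsection{Groups of diffeomorphisms}

Embed $N$ in a Euclidean space and write, for $0\leq s<r$,
\[
d_s(g,h):=\|g-h\|_{C^s}+\|g^{-1}-h^{-1}\|_{C^s},\qquad
\Theta(g):=\max\{\|Dg\|_\infty,\|D(g^{-1})\|_\infty\}.
\]
The distances $d_s$ make $\G$ a complete metrizable topological group. A map into $\G$ is \emph{H\"older} if it is H\"older for each $d_s$, with an exponent that may depend on $s$. By interpolation, this includes every H\"older map into $\Diff^r(N)$.

The action of $\mathrm{diag}(g,1)$ on rays embeds $\mathrm{GL}(d,\R)$ as a closed subgroup of $\Diff^\infty(\mathbb S^d)$. We regard $\R$ as the group of upper unipotent $2\times2$ matrices.

The group $\G$ has \emph{no small subgroups}: there is a neighborhood $\mathcal O$ of the identity such that
\begin{equation}\label{eq:nss}
g^j\in\mathcal O\ \text{ for all } j\geq1\quad\Longrightarrow\quad g=id.
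\end{equation}
Indeed, if all $g^j$ are $C^1$-close to the identity, then in a chart each vector $g^j(g(y))-g^j(y)$ differs from $g(y)-y$ by at most $\frac12|g(y)-y|$. Summing gives $|g^j(y)-y|\geq\frac j2|g(y)-y|$, which forces $g(y)=y$.

\begin{lemma}\label{lem:compare}
Let $\mathcal S\subset\G$ be compact, $c>0$, $b_n=e^{o(n)}$ and $s<r$. There are $C_s,c_s>0$ with the following property. Let $g=g_1\cdots g_m$ and $h=h_1\cdots h_m$ be words in $\mathcal S$ with $m\leq 2n+2$. Suppose that $d_0(g_i,h_i)\leq b_ne^{-cn}$ for all $i$, and that $\Theta\leq b_n$ for every product of consecutive letters of either word. Then $d_s(g,h)\leq C_se^{-c_sn}$.
\end{lemma}

\begin{proof}
Changing one letter at a time gives $d_0(g,h)\leq Cmb_n^2e^{-cn}$. Fix $t$ with $\max\{1,s\}<t<r$. By the chain rule, the $C^t$-norms of $g^{\pm1}$ and $h^{\pm1}$ are bounded by a fixed polynomial in $m$ and $b_n$ (see \cite{LW}). Now apply the interpolation inequality $\|\cdot\|_{C^s}\leq C\|\cdot\|_{C^0}^{1-s/t}\|\cdot\|_{C^t}^{s/t}$.
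\end{proof}

\subsection{Cocycles and holonomies}

From now on $f$ is a $C^1$-diffeomorphism of $M$ and $A\colon M\to\G$ is H\"older. We define $A^n$, for $n\in\Z$, by $A^1=A$ and $A^{m+n}(x)=A^m(f^nx)A^n(x)$. The cocycle has \emph{subexponential growth on} a set $X$ with $f(X)\subset X$ if
\[
\sup_{x\in X}\Theta(A^n(x))=e^{o(n)},\quad\text{as } n\to+\infty.
\]
When $X$ is not mentioned, $X=M$. Coboundaries have subexponential growth.

\begin{lemma}\label{lem:hol}
Suppose $A$ has subexponential growth on $X$. Let $P\subset X\times X$ be a compact set of pairs satisfying $d(f^nx,f^ny)\leq C\theta^n$ for all $n\geq0$, with fixed $C$ and $\theta<1$. Then
\[
H^s_{x,y}:=\lim_{n\to+\infty}A^n(y)^{-1}A^n(x)
\]
exists in $\G$ and is continuous on $P$.
\end{lemma}

\begin{proof}
The terms of indices $n$ and $n+1$ are $A^{n+1}(y)^{-1}\,g\,A^n(x)$, with $g=A(f^ny)$ and $g=A(f^nx)$ respectively. By Lemma~\ref{lem:compare} they are exponentially close in each $d_s$, uniformly on $P$.
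\end{proof}

The \emph{holonomies} $H^s$ satisfy
\[
H^s_{x,x}=id,\qquad H^s_{y,z}H^s_{x,y}=H^s_{x,z},\qquad A^n(y)H^s_{x,y}=H^s_{f^nx,f^ny}A^n(x).
\]
Letting $n\to-\infty$ instead defines $H^u$, with the same properties.

\subsection{Partial hyperbolicity and blenders}

The map $f$ is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ in which $E^s$ and $E^u$ are non-trivial and uniformly contracted by $f$ and $f^{-1}$, respectively. These bundles are tangent to the continuous \emph{strong foliations} $\W^s$ and $\W^u$. We write $\W^s_\ell(x)$ and $\W^u_\ell(x)$ for the closed balls of radius $\ell$ in the leaves, and fix a contraction rate $\theta<1$.

A set is \emph{bi-saturated} if it is a union of leaves of $\W^s$ and also of leaves of $\W^u$. The map is \emph{accessible} if $M$ is the only non-empty bi-saturated set. A foliation is \emph{minimal} if all its leaves are dense; minimality of a strong foliation implies that $f$ is transitive. The map is \emph{robustly transitive} if all $C^1$-nearby maps are transitive.

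A \emph{horseshoe} is a totally disconnected, transitive, locally maximal hyperbolic set $\Lambda$. Its stable set $W^s(\Lambda)=\bigcup_{a\in\Lambda}W^s(a)$ is a union of leaves of $\W^s$, and is exhausted by the forward invariant compact sets
\[
K^s_k:=f^{-k}\big(W^s_{loc}(\Lambda)\big),\quad k\geq0.
\]
The sets $W^u(\Lambda)$ and $K^u_k$ are defined symmetrically. We use the following weak form of the notion introduced by Bonatti and D\'iaz \cite{BD96}.

\begin{definition}\label{def:blender}
A horseshoe $\Lambda$ of a partially hyperbolic diffeomorphism is a \emph{blender} if
\begin{enumerate}
\item[(a)] its hyperbolic splitting extends to a continuous invariant splitting of $TM$;
\item[(b)] each of the sets $\{x:\W^u(x)\cap W^s(\Lambda)\neq\emptyset\}$ and $\{x:\W^s(x)\cap W^u(\Lambda)\neq\emptyset\}$ has non-empty interior.
\end{enumerate}
\end{definition}

The next statement collects the known genericity results that we need.

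\begin{theorem}\label{thm:generic}
There is a $C^1$-open and dense subset of
\begin{enumerate}
\item the space \textup{(i)} of Theorem~\ref{thm:typical} whose elements are accessible, transitive and have a blender;
\item the space \textup{(ii)} of Theorem~\ref{thm:typical} whose elements are either Anosov, or accessible and have a blender;
\item the space of Corollary~\ref{cor} whose elements have a blender and minimal strong foliations.
\end{enumerate}
\end{theorem}

Accessibility is $C^1$-open and dense by \cite{DW}, and it implies transitivity for volume preserving maps \cite{Br}. The blender in (1) is constructed by Avila, Crovisier and Wilkinson \cite{ACW} in their proof of the density of stable ergodicity. They obtain, robustly, a dominated splitting of $TM$ and a horseshoe with this splitting which is both a stable and an unstable blender. That is, its local stable set meets a $C^1$-open family of discs containing a strong unstable disc, and symmetrically for its local unstable set.

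In (2) and (3) one uses the blender-horseshoes of \cite{BD08,BD12}. Their center is uniformly contracted or expanded, so (a) holds. One half of (b) is their defining property, and the other half follows from transversality. Minimality in (3) is due to \cite{BDU,RRU}; see \cite{DGS} for the combined statement.

\subsection{Reduction to a criterion}

We shall apply the theorem of Avila, Kocsard and Liu in the following form, obtained by using it for each $s\in(1,r)$.

\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.2]{AKL}}]\label{thm:AKL}
If $\Lambda$ is a transitive, locally maximal hyperbolic set and $A$ satisfies \textup{(POC)} on $\Lambda$, then \eqref{eq:coh} has a H\"older solution $u\colon\Lambda\to\G$.
\end{theorem}

By transitivity, continuous solutions are unique up to right multiplication by a constant. Theorems~\ref{thm:typical} and~\ref{thm:minimal} will be deduced from the following criterion.

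\begin{theorem}\label{thm:criterion}
Let $f$ be a transitive partially hyperbolic diffeomorphism with a blender. Suppose that $\emptyset$ and $M$ are the only closed, invariant, bi-saturated sets. Then every H\"older cocycle $A\colon M\to\G$ which satisfies \textup{(POC)} and has subexponential growth is a coboundary.
\end{theorem}

\section{Vanishing of fibered Lyapunov exponents}

The next proposition is a version of the fiber closing argument of \cite{AKL}. It assumes no hyperbolicity of the base, and it allows the shadowing error to be spread uniformly along the orbit segment.

\begin{proposition}\label{prop:exp}
Suppose there is $K>0$ with the following property. For every small $\delta>0$, all sufficiently large $n$ and every $x\in M$, there is $z\in M$ such that
\begin{equation}\label{eq:shadow}
\max_{0\leq i\leq n}d(f^ix,f^iz)\leq e^{-\delta n}\quad\text{and}\quad\Theta(A^n(z))\leq e^{K\delta n}.
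\end{equation}
Then $A$ has subexponential growth.
\end{proposition}

\begin{proof}
Suppose not. By the semi-uniform subadditive ergodic theorem \cite{Sch}, the skew product $(x,y)\mapsto(f(x),A(x)y)$ of $M\times N$ has an ergodic measure with a non-zero Lyapunov exponent along the fibers. The hypothesis is symmetric under time reversal, so we may assume that some exponent is positive. Let $\lambda$ be the smallest positive one.

Choose $\beta\in(0,1)$ such that $A$ is $\beta$-H\"older for $d_1$ and bounded in $C^{1+\beta}$. Then fix a small $\delta<\lambda/(2K)$ and $0<\eta<\min\{\beta^2\delta/2,\lambda/8\}$.

Let $(x_i,y_i)$ be an Oseledets regular orbit. Put $L_i:=DA(x_i)(y_i)$, and let $L_{j,i}\colon T_{y_i}N\to T_{y_j}N$ be the derivative of $A^{j-i}(x_i)$. Let $\pi_i$ be the projection onto the sum of the Oseledets spaces with positive exponent, along the sum of the others, and put $\pi_i':=I-\pi_i$. For large $n$ and $0\leq i,j\leq n$, regularity gives
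\begin{equation}\label{eq:osel}
\|L_{j,i}\pi'_i\|\leq e^{\eta n}\ \ (j\geq i),\qquad
\|L_{j,i}\pi_i\|\leq e^{\eta n}e^{-\lambda(i-j)}\ \ (j\leq i).
\end{equation}
For a sequence $b_i\in T_{y_i}N$, $1\leq i\leq n$, define
\[
(Sb)_j:=\sum_{i\leq j}L_{j,i}\pi_i'b_i-\sum_{i>j}L_{j,i}\pi_ib_i,\quad 0\leq j\leq n.
\]
Then $(Sb)_{j+1}=L_j(Sb)_j+b_{j+1}$ and $\pi_n(Sb)_n=0$. By \eqref{eq:osel}, $S$ has norm at most $ne^{\eta n}$, both for the maximum norm and for the weighted norm
\[
\|v\|_*:=\max_j e^{\lambda(n-j)}|v_j|.
\]

Let $z$ be given by \eqref{eq:shadow} for $x=x_0$, and write
\[
\exp_{y_{i+1}}^{-1}\circ A(f^iz)\circ\exp_{y_i}=L_i+R_i.
\]
We have $|R_i(0)|\leq Ce^{-\beta\delta n}$. On the ball of radius $\rho:=e^{-\beta\delta n/2}$ we have $\|DR_i\|\leq\kappa:=Ce^{-\beta^2\delta n/2}$. For large $n$,
\[
ne^{\eta n}\kappa\leq\tfrac12\quad\text{and}\quad ne^{\eta n}|R_i(0)|\leq\tfrac\rho2.
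\]
Hence $v\mapsto S\big((R_{i-1}(v_{i-1}))_i\big)$ is a contraction of the ball $\max_j|v_j|\leq\rho$. Its fixed point satisfies $v_{j+1}=(L_j+R_j)(v_j)$. So the points $\exp_{y_j}v_j$ form a fiber orbit over $z$.

We now find an expanded vector along this orbit. Take a unit vector $e$ in the image of $\pi_n$, and put $\xi_j:=L_{j,n}e$, so that $\|\xi\|_*\leq e^{\eta n}$. The linear map $w\mapsto S\big((DR_{i-1}(v_{i-1})w_{i-1})_i\big)$ has norm at most $\frac12$ for $\|\cdot\|_*$. Therefore there is $w$ with
\[
w=\xi+S\big((DR_{i-1}(v_{i-1})w_{i-1})_i\big),\qquad \|w\|_*\leq2e^{\eta n}.
\]
It satisfies $w_{j+1}=(L_j+DR_j(v_j))w_j$ and $\pi_nw_n=e$. Thus $|w_n|\geq e^{-\eta n}$ and $|w_0|\leq2e^{(\eta-\lambda)n}$. We conclude that $\Theta(A^n(z))\geq C^{-1}e^{(\lambda-2\eta)n}$, which contradicts \eqref{eq:shadow} for large $n$.
\end{proof}

\section{Cocycles along a blender}\label{sec:blender}

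In this section $f$ is a transitive partially hyperbolic diffeomorphism with a blender $\Lambda$, and $A$ satisfies (POC). Let $u\colon\Lambda\to\G$ be given by Theorem~\ref{thm:AKL}.

\subsection{The solution on stable and unstable sets}

\begin{lemma}\label{lem:extend}
For $a\in\Lambda$ and $y\in W^s(a)$, the element
\[
u^s(y):=H^s_{a,y}u(a)=\lim_{n\to+\infty}A^n(y)^{-1}u(f^na)
\]
exists and does not depend on $a$. The map $u^s\colon W^s(\Lambda)\to\G$ solves \eqref{eq:coh} and is continuous on each $K^s_k$. The same holds for the analogous map $u^u\colon W^u(\Lambda)\to\G$.
\end{lemma}

\begin{proof}
On $\Lambda$ we have $A^n(a)=u(f^na)u(a)^{-1}$, so $\Theta(A^n(a))$ is bounded. Given $\varepsilon>0$, there is therefore $n_1$ such that $\Theta(A^{n_1})\leq e^{\varepsilon n_1}$ on a neighborhood of $\Lambda$. Forward orbits of $K_k^s$ remain in that neighborhood after a uniform time. So $A$ has subexponential growth on $K^s_k$.

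Lemma~\ref{lem:hol} now applies to the compact set of pairs $(a,y)$ with $f^ky\in W^s_{loc}(f^ka)$. If also $y\in W^s(a')$, then $u(f^na)$ and $u(f^na')$ are exponentially close, so they give the same limit. Hence $u^s$ is well defined. It is continuous on $K^s_k$ because this set is a quotient of the compact set of pairs. The identity $u^s(fy)=A(y)u^s(y)$ follows from the formula.
\end{proof}

\begin{lemma}\label{lem:homoclinic}
If $z\in W^s(\Lambda)\cap W^u(\Lambda)$, then $u^s(z)=u^u(z)$.
\end{lemma}

\begin{proof}
Let $\Lambda_z$ be the union of $\Lambda$ and the orbit of $z$. It is compact, totally disconnected and chain transitive. It is also hyperbolic. Indeed, the bundles of Definition~\ref{def:blender}(a) are contracted and expanded along orbit segments near $\Lambda$, and only finitely many points of $\Lambda_z$ lie outside any neighborhood of $\Lambda$.

A totally disconnected hyperbolic set is contained in a locally maximal one \cite{An}. By the spectral decomposition, $\Lambda_z$ lies in a transitive, locally maximal hyperbolic set $\Lambda'$. Theorem~\ref{thm:AKL} gives a H\"older solution $u'$ on $\Lambda'$, which we normalize so that $u'=u$ on $\Lambda$.

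Let $z\in W^s(a)$. We have $u'(z)=A^n(z)^{-1}u'(f^nz)$. Here $u'(f^nz)$ is exponentially close to $u(f^na)$, while $\Theta(A^n(z))=e^{o(n)}$. Hence $u'(z)=u^s(z)$. Symmetrically, $u'(z)=u^u(z)$.
\end{proof}

\subsection{Shadowing by homoclinic orbits}

Consider the compact sets
\[
P^u_k:=\{(x,y):y\in\W^u_k(x)\cap K^s_k\},\qquad
P^s_k:=\{(x,z):z\in\W^s_k(x)\cap K^u_k\}.
\]
The two sets in Definition~\ref{def:blender}(b) are invariant, so by transitivity their interiors intersect. They are the increasing unions of the first coordinate projections of the sets $P^u_k$ and $P^s_k$. By Baire's theorem, we can fix $k$ and a non-empty open set $B_0$ contained in the projections of both $P^u_k$ and $P^s_k$.

\begin{proposition}\label{prop:growth}
If $\W^s$ and $\W^u$ are minimal, then $A$ has subexponential growth.
\end{proposition}

\begin{proof}
By minimality and compactness, every strong leaf meets $B_0$ within a uniform distance of any of its points. So there is $\ell$ such that, for all $x\in M$, the ball $\W^u_\ell(x)$ meets $K^s_k$ and the ball $\W^s_\ell(x)$ meets $K^u_k$.

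Given $x\in M$ and $n\geq1$, choose
\[
y\in\W^u_\ell(f^nx)\cap K^s_k,\qquad z\in\W^s_\ell(f^{-n}y)\cap K^u_k.
\]
Then
\begin{equation}\label{eq:tent}
d(f^ix,f^iz)\leq C(\theta^{i}+\theta^{n-i}),\quad 0\leq i\leq n.
\end{equation}
The point $f^nz$ lies on the strong stable leaf of $y$, at bounded distance from $y$. Hence $f^nz\in K^s_{k'}$ for some $k'$ independent of $x$ and $n$. In particular $z\in W^s(\Lambda)\cap W^u(\Lambda)$, and Lemma~\ref{lem:homoclinic} gives
\[
A^n(z)=u^s(f^nz)\,u^u(z)^{-1}\in u^s(K^s_{k'})\,u^u(K^u_k)^{-1}.
\]
The last set is compact, so $\Theta(A^n(z))\leq D$ for a uniform constant $D$.

Given $\delta>0$, put $m:=\lceil2\delta n/|\log\theta|\rceil$. Apply this construction to the segment from $f^{-m}x$ to $f^{n+m}x$, and discard $m$ iterates at each end. By \eqref{eq:tent}, we get a point that $2C\theta^m$-shadows $x$ for $n$ iterates. At this point, $\Theta(A^n)\leq D\max_M\Theta(A)^{2m}$. This is \eqref{eq:shadow} for large $n$, with $K$ independent of $\delta$, and Proposition~\ref{prop:exp} applies.
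\end{proof}

\subsection{Returns to an open set}

Now we drop minimality and assume instead that $A$ has subexponential growth. By Lemma~\ref{lem:hol}, holonomies exist along all strong leaves. They are continuous on pairs at bounded distance in a leaf. By the definition of $u^s$,
\begin{equation}\label{eq:us-inv}
u^s(y')=H^s_{y,y'}u^s(y),\quad\forall y\in W^s(\Lambda),\ \forall y'\in\W^s(y).
\end{equation}

\begin{proposition}\label{prop:return}
For every neighborhood $\mathcal O$ of the identity in $\G$, there are a non-empty open set $B\subset M$, an integer $n_0$ and a compact set $\K\subset\G$ such that $\K^{-1}\K\subset\mathcal O$ and
\[
A^n(x)\in\K,\quad\text{whenever } x,f^nx\in B\text{ and } n\geq n_0.
\]
\end{proposition}

\begin{proof}
Define continuous maps $v^u\colon P^u_k\to\G$ and $v^s\colon P^s_k\to\G$ by
\[
v^u(x,y):=H^u_{y,x}u^s(y),\qquad v^s(x,z):=H^s_{z,x}u^u(z).
\]
Fix a metric on $\G$ and $\varepsilon>0$. Cover $P^u_k$ by finitely many compact subsets on which $v^u$ oscillates by less than $\varepsilon$. Their projections are closed and cover $B_0$, so one of them contains a non-empty open subset of $B_0$. Repeat the argument with $P^s_k$ inside that open subset. We obtain compact sets $Q^u\subset P^u_k$ and $Q^s\subset P^s_k$ such that $v^u(Q^u)$ and $v^s(Q^s)$ have diameter less than $\varepsilon$, and whose projections contain a common non-empty open set $B_1$. Let $B$ be a non-empty open set with $\overline B\subset B_1$.

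Let $x,f^nx\in B$ with $n\geq n_0$. Choose $y$ with $(f^nx,y)\in Q^u$, and put $x':=f^{-n}y$. Then $x'\in\W^u_{\ell_0}(x)$, where $\ell_0:=Ck\theta^{n_0}$. If $n_0$ is large, then $x'\in B_1$, so there is $z$ with $(x',z)\in Q^s$.

Since $x'\in W^s(\Lambda)$ and $z\in\W^s(x')$, the point $z$ belongs to $W^s(\Lambda)\cap W^u(\Lambda)$. Lemma~\ref{lem:homoclinic} and \eqref{eq:us-inv} give $v^s(x',z)=u^s(x')$. Therefore
\[
v^u(f^nx,y)=H^u_{y,f^nx}A^n(x')u^s(x')=A^n(x)H^u_{x',x}v^s(x',z).
\]
This shows that
\[
A^n(x)\in\K:=v^u(Q^u)\,v^s(Q^s)^{-1}\,\mathcal H,
\]
where $\mathcal H$ is the compact set of unstable holonomies between points at distance at most $\ell_0$ in a leaf.

The three factors of $\K$ lie in compact sets that do not depend on $\varepsilon$ or $n_0$. Their diameters tend to zero as $\varepsilon\to0$ and $n_0\to\infty$. By uniform continuity of the group operations on compact sets, $\K^{-1}\K\subset\mathcal O$ for small $\varepsilon$ and large $n_0$.
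\end{proof}

\section{Closing lemmas for toral automorphisms}

Let $f$ be an ergodic automorphism of $\T^d$, so that no eigenvalue is a root of unity. Write $\R^d=E^s\oplus E^c\oplus E^u$, according to whether the eigenvalues have modulus less than, equal to or greater than one. The lemmas below are quantitative forms of the approximation by periodic orbits studied by Marcus \cite{Mar} and Lind \cite{Lin}.

\begin{lemma}\label{lem:close}
There is $C>0$ such that, for all $x\in\T^d$ and $n\geq1$, some $p\in\Fix(f^n)$ satisfies
\[
d(f^ix,f^ip)\leq Cn^C\,d(x,f^nx),\quad 0\leq i\leq n.
\]
\end{lemma}

\begin{proof}
Write $f^nx=x+w$ with $|w|=d(x,f^nx)$, and take $p:=x-(f^n-I)^{-1}w$. We have to bound $f^i(f^n-I)^{-1}$ for $0\leq i\leq n$. On $E^s$ and on $E^u$ it is uniformly bounded.

On $E^c$ the powers of $f$ grow at most polynomially. Every eigenvalue $\zeta$ there is algebraic and is not a root of unity. So Baker's theorem \cite[Theorem 3.1]{Bak} gives $|\zeta^n-1|\geq C^{-1}n^{-C}$, and Cramer's rule yields a polynomial bound.
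\end{proof}

\begin{lemma}\label{lem:dense}
There is $a\in(0,1)$ such that, for all large $\rho$, the ball of radius $\rho$ in $E^u$ projects to a $\rho^{-a}$-dense subset of $\T^d$.
\end{lemma}

\begin{proof}
The annihilator of $E^u$ contains no non-zero integer vector. Otherwise the transpose of $f$ would have a non-zero rational invariant subspace with all eigenvalues in the closed unit disc, and these would be roots of unity by Kronecker's theorem. In this situation, Katznelson's lemma \cite[Lemma 3]{Ktz} states that the restriction to $E^u$ of any non-zero integer covector $k$ has norm at least $C^{-1}|k|^{-d}$. Hence the average of $e^{2\pi i k\cdot v}$ over a cube inscribed in our ball is at most $C|k|^d/\rho$ in modulus.

Let $\psi\geq0$ be a rescaled bump function with integral one, supported in a given ball of radius $\eta$ in $\T^d$. Then $\sum_k|k|^d|\hat\psi(k)|\leq C\eta^{-b}$ for some $b=b(d)>1$. So the average of $\psi$ over the cube is at least $1-C\eta^{-b}/\rho$. For $\eta=\rho^{-1/(2b)}$ and large $\rho$, this is positive.
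\end{proof}

\begin{lemma}\label{lem:gap}
There is $c>0$ with the following property. Let $\gamma>0$, let $n$ be large in terms of $\gamma$, and let $\gamma n\leq m\leq n$. Then for every $x\in\T^d$, some $p\in\Fix(f^{n+m})$ satisfies
\[
d(f^ix,f^ip)\leq e^{-cm},\quad 0\leq i\leq n.
\]
\end{lemma}

\begin{proof}
Choose $\lambda>0$ with $\|f^{-j}|_{E^u}\|\leq Ce^{-\lambda j}$ for $j\geq0$. By Lemma~\ref{lem:dense}, there is $w\in E^u$ with $|w|\leq e^{\lambda m/2}$ and $d(f^{n+m}x+w,x)\leq e^{-a\lambda m/2}$. The point $x':=x+f^{-(n+m)}w$ satisfies
\[
\max_{0\leq i\leq n}d(f^ix,f^ix')\leq Ce^{-\lambda m/2},\qquad d(x',f^{n+m}x')\leq Ce^{-a\lambda m/2}.
\]
Apply Lemma~\ref{lem:close} to $x'$. Since $m\geq\gamma n$, the polynomial factor is absorbed by taking $c:=a\lambda/4$.
\end{proof}

\section{Proof of main results}

The necessity of the conditions is clear in all the statements, so we only prove sufficiency.

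\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We study an orbit closure of the skew product, in the spirit of Gottschalk and Hedlund \cite{GH}. Take $\mathcal O$ as in \eqref{eq:nss}, and let $B$, $n_0$ and $\K$ be given by Proposition~\ref{prop:return}. Choose $x_0\in B$ whose forward and backward orbits are both dense. Define
\[
\Gamma:=\overline{\{(f^nx_0,A^n(x_0)):n\in\Z\}}\subset M\times\G,\qquad\Gamma_x:=\{g:(x,g)\in\Gamma\}.
\]
Then $\Gamma_{fx}=A(x)\Gamma_x$. It suffices to show that $\Gamma$ is the graph of a continuous map.

\emph{Step 1: the fibers over $B$.} Let $n\in\Z$ with $f^nx_0\in B$. Choose $m\geq n_0+|n|$ with $f^mx_0\in B$. Then
\[
A^n(x_0)=A^{m-n}(f^nx_0)^{-1}A^m(x_0)\in\K^{-1}\K.
\]
Hence, for every $x\in B$, the fiber $\Gamma_x$ is a non-empty subset of the compact set $\K^{-1}\K\subset\mathcal O$.

If $g\in\Gamma_{x_0}$, then $\Gamma$ contains the orbit closure of $(x_0,g)$, which is the right translate of $\Gamma$ by $g$. So $g^j\in\Gamma_{x_0}\subset\mathcal O$ for all $j\geq1$. By \eqref{eq:nss}, $\Gamma_{x_0}=\{id\}$. By compactness, it follows that
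\begin{equation}\label{eq:recur}
f^{n_i}x_0\to x_0\quad\Longrightarrow\quad A^{n_i}(x_0)\to id.
\end{equation}

\emph{Step 2: invariance under holonomies.} Let $y\in\W^s(x_0)$. Its forward orbit is dense, so it visits $B$, and therefore $\Gamma_y\neq\emptyset$. Write an element of $\Gamma_y$ as $H^s_{x_0,y}\,g$. For all $n$,
\[
\big(f^ny,\ H^s_{f^nx_0,f^ny}A^n(x_0)\,g\big)\in\Gamma.
\]
Take $n_i\to+\infty$ with $f^{n_i}x_0\to x_0$. The holonomy tends to the identity, so \eqref{eq:recur} gives $g\in\Gamma_{x_0}$, that is, $g=id$.

Thus $H^s_{x_0,y}\in\Gamma_y$. By invariance, $H^s_{f^nx_0,y}A^n(x_0)\in\Gamma_y$ for every $n\in\Z$ and every $y\in\W^s(f^nx_0)$. Both the foliation and the holonomies are continuous, so we may pass to the closure. We get $H^s_{x,y}\Gamma_x\subset\Gamma_y$ for all $x\in M$ and $y\in\W^s(x)$. Exchanging $x$ and $y$, and then reversing time, we obtain
\begin{equation}\label{eq:sat}
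\Gamma_y=H^s_{x,y}\Gamma_x\ \ \text{if } y\in\W^s(x),\qquad
\Gamma_y=H^u_{x,y}\Gamma_x\ \ \text{if } y\in\W^u(x).
\end{equation}

\emph{Step 3: $\Gamma$ is compact.} Let $U$ be the set of points having a neighborhood over which $\Gamma$ is relatively compact. It is open and invariant, and it contains $B$.

It is also bi-saturated. Suppose $x\in U$ and $y\in\W^s_\ell(x)$. Every point $y'$ near $y$ lies in $\W^s_{\ell+1}(x')$ for some $x'$ near $x$. By \eqref{eq:sat}, $\Gamma_{y'}=H^s_{x',y'}\Gamma_{x'}$, and these holonomies lie in a compact set. So $y\in U$. The same argument works for $\W^u$.

The complement of $U$ is thus a proper, closed, invariant, bi-saturated set, so it is empty. Hence $\Gamma$ is compact and projects onto $M$.

\emph{Step 4: $\Gamma$ is a graph.} For $\varepsilon>0$, let $Z_\varepsilon$ be the set of points $x$ such that $d_0(g^{-1}g',id)\geq\varepsilon$ for some $g,g'\in\Gamma_x$. It is closed, because $\Gamma$ is compact. The set $\Gamma_x^{-1}\Gamma_x$ does not change when $\Gamma_x$ is multiplied on the left, so $Z_\varepsilon$ is invariant and, by \eqref{eq:sat}, bi-saturated. It does not contain $x_0$, so it is empty.

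Therefore $\Gamma$ is the graph of a map $u\colon M\to\G$, which is continuous because $\Gamma$ is compact. This map solves \eqref{eq:coh} and takes values in the closed group generated by $A(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Take the open and dense sets of Theorem~\ref{thm:generic}(1) and (2). If $f$ is Anosov, apply Liv\v{s}ic's theorem and Theorem~\ref{thm:AKL}. Otherwise $f$ is transitive, accessible and has a blender, so statement (2) follows from Theorem~\ref{thm:criterion}.

A real cocycle, seen in $\Diff^\infty(\mathbb S^2)$, has polynomial growth. So we get a continuous real solution in statement (1). Over an accessible partially hyperbolic diffeomorphism, every continuous solution of a real cohomological equation with H\"older data is H\"older \cite[Theorem A]{Wil}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal} and Corollary~\ref{cor}]
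By minimality, $f$ is transitive and has no proper non-empty closed bi-saturated set. By Proposition~\ref{prop:growth}, (POC) implies subexponential growth. So Theorem~\ref{thm:criterion} applies. The corollary follows from Theorem~\ref{thm:generic}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
If $p\in\Fix(f^{n+m})$, then (POC) gives
\begin{equation}\label{eq:flip}
f^np=f^{-m}p\quad\text{and}\quad A^n(p)=A^{-m}(p).
\end{equation}
For small $\delta$, apply Lemma~\ref{lem:gap} with $m=\lceil\delta n/c\rceil$. By \eqref{eq:flip}, $\Theta(A^n(p))\leq\max\Theta(A)^m$, so \eqref{eq:shadow} holds with $z=p$. By Proposition~\ref{prop:exp}, $A$ has subexponential growth.

Fix $s\in[1,r)$. For $n\in\Z$, consider the set
\[
T_n:=\{(x,f^nx,A^n(x)):x\in\T^d\}\subset\T^d\times\T^d\times\G,
\]
where distances are measured by $d+d+d_s$. Let $n>0$ be large, and let $p$ be given by Lemma~\ref{lem:gap} with $m=\lfloor n/2\rfloor$. By Lemma~\ref{lem:compare}, the triples of $x$ and $p$ in $T_n$ are at distance at most $C_se^{-c_sn}$. By \eqref{eq:flip}, the triple of $p$ also belongs to $T_{-m}$.

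The isometry $(x,y,g)\mapsto(y,x,g^{-1})$ exchanges $T_n$ and $T_{-n}$. So, enlarging $C_s$ to cover small $|n|$, for all $n\neq0$ every element of $T_n$ is within $C_se^{-c_s|n|}$ of some $T_j$ with $|j|\leq|n|/2$. Iterating and summing the errors, we obtain for every $k\geq1$:
\begin{equation}\label{eq:short}
\text{every element of }\bigcup_{n\in\Z}T_n\text{ is within } C'_se^{-c_sk}\text{ of }\bigcup_{|j|\leq k}T_j.
\end{equation}
Taking $k=1$, we see that the family of all $A^n(x)$ is bounded for each $d_s$.

Now suppose that $d(x,f^nx)\leq\eta<\frac12$, with $n\in\Z$ arbitrary. Apply \eqref{eq:short} with $s=1$ and $k=\lceil\log(1/\eta)\rceil$. We get $x'$ and $|j|\leq k$ such that
\[
d(x',f^jx')\leq C\eta^{c'}\quad\text{and}\quad d_0(A^n(x),A^j(x'))\leq C\eta^{c'},
\]
where $c':=\min\{1,c_1\}$. If $j=0$, then $A^j(x')=id$. Otherwise, by Lemma~\ref{lem:close}, the segment between $x'$ and $f^jx'$ is $Ck^C\eta^{c'}$-shadowed by an orbit of period $|j|$. On that orbit $A^j=id$.

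Let $\alpha$ be a H\"older exponent of $A$ for $d_0$. All products of the cocycle are uniformly Lipschitz, so changing one letter at a time gives
\[
d_0(A^j(x'),id)\leq Ck\,(k^C\eta^{c'})^\alpha.
\]
Since $k=O(\log(1/\eta))$, there is $\sigma>0$ such that
\[
d_0(A^n(x),id)\leq C\,d(x,f^nx)^\sigma,\quad\forall x\in\T^d,\ \forall n\in\Z.
\]

Finally, take a point $x_0$ with dense orbit and set $u(f^nx_0):=A^n(x_0)$. We have $u(f^{n}x_0)=A^{n-i}(f^ix_0)u(f^ix_0)$, and $u$ is bounded for every $d_s$. So the last estimate shows that $u$ is H\"older for $d_0$ on this orbit, and by interpolation it is H\"older for every $d_s$. It extends to a H\"older solution of \eqref{eq:coh} on $\T^d$.
\end{proof}

\end{document}
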